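\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\usepackage{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fL}{\mathfrak L}
\newcommand{\Y}{\mathscr Y}
\newcommand{\sA}{\mathscr A}
\newcommand{\sB}{\mathscr B}
\newcommand{\sC}{\mathscr C}
\newcommand{\sE}{\mathscr E}
\newcommand{\sF}{\mathscr F}
\newcommand{\bS}{\mathbb S}
\newcommand{\bH}{\mathbb H}
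\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sfq}{\mathsf q}
\newcommand{\sfa}{\mathsf a}
\newcommand{\sfM}{\mathsf M}
\newcommand{\sfN}{\mathsf N}
\newcommand{\la}{\lambda}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\den}{\operatorname{den}}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\Res}{\operatorname*{Res}}

\begin{document}

\title[Toroidal Schur-Weyl duality in types D and E]{Schur-Weyl duality for affine Yangians and quantum toroidal algebras of types D and E}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend toroidal Schur-Weyl duality from type A to the types $D_r$ ($r\ge5$), $E_6$, $E_7$, $E_8$, with no restriction on the level. The dual of the affine Yangian is a tensor product of four spherical Cherednik algebras of type A, one for the trivalent node and one for each end of the Dynkin diagram. This classifies the simple modules with finitely many weights in terms of simple modules over Cherednik algebras. For the quantum toroidal algebra we obtain the same duality with double affine Hecke algebras, on modules that are locally finite for the Cartan currents.

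\medskip
\noindent{\bf Keywords:} Schur-Weyl duality, double affine Hecke algebra, affine Yangian, quantum toroidal algebra, McKay correspondence
\end{abstract}

\maketitle

\section{Introduction}
Varagnolo and Vasserot \cite{VV96} found a Schur-Weyl duality between double affine Hecke algebras (DAHA) and quantum toroidal algebras of type A. Guay \cite{Gua05,Gua07} obtained its degenerations, one of which pairs trigonometric Cherednik algebras with affine Yangians. Lu \cite{Lu21} proved the toroidal duality for $\mathfrak{sl}_{m|n}$, and the degenerate super versions that he asked about were studied by Guay, Jankovic and Ueda \cite{GJU24}.

These dualities describe modules that the usual highest weight theory does not reach. The modules have trivial central charge and finitely many weights for the underlying finite-dimensional Lie algebra $\g$. We call them \emph{bounded}. They are the toroidal counterparts of the finite-dimensional modules over quantum affine algebras. All the dualities above are built on the vector representation of $\mathfrak{gl}_n$ or $\mathfrak{gl}_{m|n}$. For other $\g$, as far as we know, neither the bounded modules nor a dual algebra have been determined.

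\medskip

We determine both in types D and E. The Dynkin diagram has a trivalent node $o$ and three end nodes. For each of these four nodes $a$, let $p_a$ be one plus the distance from $a$ to $o$. Thus $p_o=1$, and in Bourbaki's numbering the data are as follows.
\[
\begin{array}{|c|c|c|c|}
\hline
\g & o & \text{end nodes } a & p_a\\ \hline
D_r & r-2 & r-1,\ r,\ 1 & 2,\ 2,\ r-2\\ \hline
E_6 & 4 & 2,\ 1,\ 6 & 2,\ 3,\ 3\\ \hline
E_7 & 4 & 2,\ 1,\ 7 & 2,\ 3,\ 4\\ \hline
E_8 & 4 & 2,\ 1,\ 8 & 2,\ 3,\ 5\\ \hline
\end{array}
\]
We prove that a dominant weight $\la=\sum\la_i\omega_i$ is the highest weight of a bounded module over the affine Yangian if and only if it is supported on these four nodes. In contrast, every dominant weight occurs for the toroidal Lie algebra. For such $\la$, the algebra that governs the highest weight space is
\[
\bigotimes_a\ \bS_{\la_a}(p_a),
\]
where $\bS_\ell(p)$ is the spherical trigonometric Cherednik algebra of $\mathfrak{gl}_\ell$ with parameters in the ratio $1:p$. See Theorem \ref{thm:main}. For the quantum toroidal algebra with parameter $\sfq$, the factors become spherical DAHAs with $\zeta=\sfq^{2p_a}$. In that case we treat the modules that are locally finite for the Cartan currents, see Theorem \ref{thm:toroidal}.

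In type A, bounded modules with a fundamental highest weight appear as the extremal loop weight modules of Hernandez and Mansuy \cite{Her09,Man14} and the vector representations of \cite{FJMM13}. Similar explicit modules can be written down for minuscule weights in other types, and we claim no novelty for those. Our result decides which fundamental weights occur. In particular, it produces bounded modules in type $E_8$, where no weight is minuscule.

\medskip

The method of \cite{VV96,Lu21} glues two affine Schur-Weyl dualities and is not available here. We argue in three steps. First, we restrict the highest weights using Chari's braid group action on $\ell$-weights \cite{Cha02}. We compute this action in a model suggested by Lusztig's work on the K-theory of Kleinian resolutions \cite{Lus99}. Second, we construct a bounded module from each orbit on $\mathbb P^1$ of the McKay group of $\g$. It is a limit of pieces of the basic module of Nakajima and Varagnolo \cite{Nak01,Var00}. The limit is in the spirit of \cite{HJ12} and reverses the semi-infinite wedge construction of \cite{VV98,FJMM13}. Third, we find the Cherednik algebras in the Drinfeld tensor products \cite{GTL17} of these modules. The theory of Weyl modules \cite{FL04,CFK10} shows that nothing else acts on the highest weight space. We pass to the quantum toroidal algebra by the equivalence of Gautam and Toledano Laredo \cite{GTL16}.

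\section{Preliminaries}
Let $\g$ be of type $D_r$ ($r\ge5$), $E_6$, $E_7$ or $E_8$. Let $I$ be its set of nodes, $\hat I=I\sqcup\{0\}$, and $(\sfa_{ij})_{i,j\in\hat I}$ the affine Cartan matrix. Let $Q\subset P$ be the root and weight lattices of $\g$, and write $\beta_i=(\beta,\alpha_i)$ for $\beta\in P$.

Let $J\subsetneq I$ consist of $o$ and the three end nodes. The path from $o$ to an end node $a$ is labelled $o=(a,0),(a,1),\dots,(a,p_a-1)=a$. A dominant $\la\in P$ is \emph{admissible} if $\la_i=0$ for all $i\in I\setminus J$.

Let $\hat W$ be the affine Weyl group. For $w\in\hat W$, let $\Inv(w)$ be the set of positive affine roots $\gamma=\bar\gamma+k\delta$ with $w\gamma<0$. For $\beta\in Q$, let $w_\beta$ be the translation that acts on roots by $\gamma\mapsto\gamma-(\beta,\bar\gamma)\delta$. If $\beta$ is dominant, then
\begin{equation}\label{eq:inv}
\Inv(w_\beta)=\{\alpha+k\delta\mid \alpha\text{ a positive root of }\g,\ 0\le k<(\beta,\alpha)\}.
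\end{equation}

\subsection{Cherednik algebras}
Fix $\ell,p\in\Z_{>0}$. Let $\sigma_k$ exchange the $k$-th and $(k+1)$-st variables, and let $\tau_k$ be the substitution $y_k\mapsto y_k+p$. We define the algebras by their faithful polynomial representations, see \cite{Che05}.

\begin{dfn}
The \emph{trigonometric Cherednik algebra} $\bH_\ell(p)$ is the algebra of operators on $\C[y_1,\dots,y_\ell]$ generated by the $y_k$, $s_k$ and $\pi^{\pm1}$, where
\[
s_k=1+\frac{y_k-y_{k+1}+1}{y_k-y_{k+1}}(\sigma_k-1),\qquad (\pi f)(y)=f(y_\ell+p,y_1,\dots,y_{\ell-1}).
\]
Let $\sfq,\zeta\in\C^\times$, with $\sfq$ not a root of unity. The \emph{double affine Hecke algebra} $\ddot\bH_\ell(\zeta)$ is the algebra of operators on $\C[Y_1^{\pm1},\dots,Y_\ell^{\pm1}]$ generated by the $Y_k^{\pm1}$, $\mathsf T_k$ and $\pi^{\pm1}$, where
\[
\mathsf T_k=\sfq^2+\frac{\sfq^2Y_k-Y_{k+1}}{Y_k-Y_{k+1}}(\sigma_k-1),\qquad (\pi f)(Y)=f(\zeta Y_\ell,Y_1,\dots,Y_{\ell-1}).
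\]
We only use $\zeta=\sfq^{2p}$. The \emph{spherical subalgebras} are $\bS_\ell(p)=e\bH_\ell(p)e$ and $\ddot\bS_\ell(\zeta)=e\ddot\bH_\ell(\zeta)e$, where $e$ is the symmetrizing idempotent for the $s_k$, respectively the $\mathsf T_k$. For $\ell=0$ both are $\C$.
\end{dfn}

We recall some standard facts. The $s_k$ and $\pi$ generate a group $\fS_\ell\ltimes\Z^\ell$, whose lattice is generated by $X_k=s_k\cdots s_{\ell-1}\pi s_1\cdots s_{k-1}$. This group is a basis of $\bH_\ell(p)$ over $\C[y]$. Through its action on symmetric polynomials, $\bS_\ell(p)$ is a subalgebra of the algebra $\C(y)[\tau_1^{\pm1},\dots,\tau_\ell^{\pm1}]$ of difference operators. The elements $\sum_kX_k^{\pm1}$ act by
\[
D^\pm=\sum_{k=1}^\ell\ \prod_{l\ne k}\frac{y_k-y_l\pm1}{y_k-y_l}\ \tau_k^{\pm1}.
\]
Filter operators by the degree of their coefficients, the degree of a fraction being that of the numerator minus that of the denominator. The symbols of $s_k$ and $X_k$ are $\sigma_k$ and $\tau_k$, so
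\begin{equation}\label{eq:grS}
\gr\bS_\ell(p)=\C[\tau_1^{\pm1},y_1,\dots,\tau_\ell^{\pm1},y_\ell]^{\fS_\ell}.
\end{equation}

\begin{lem}[cf. \cite{KN18}]\label{lem:gen}
The algebra $\bS_\ell(p)$ is generated by $\C[y]^{\fS_\ell}$ and $D^\pm$.
\end{lem}
\begin{proof}
The algebra \eqref{eq:grS} is generated by the sums $\mathsf p_{m,n}=\sum_k\tau_k^my_k^n$. The given elements provide the symbols $\mathsf p_{0,n}$ and $\mathsf p_{\pm1,0}$. Commutators provide the others, since $\{\mathsf p_{\pm1,0},\mathsf p_{m,n+1}\}=\pm p(n+1)\mathsf p_{m\pm1,n}$.
\end{proof}

Write $\sfq=e^{\pi\sqrt{-1}\hbar}$, so that $\hbar\notin\mathbb Q$. Fix a set $\Omega=\Omega+\frac12\Z$ of representatives of $\C/\hbar^{-1}\Z$. Then $y\mapsto\sfq^{2y}$ is a bijection $\Omega\to\C^\times$. A module over one of the four algebras above is \emph{locally finite} if the symmetric polynomials in $y$, respectively $Y^{\pm1}$, act locally finitely.

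\begin{lem}[cf. \cite{Lus89,VV04}]\label{lem:exp}
Locally finite $\ddot\bS_\ell(\sfq^{2p})$-modules form a category equivalent to that of locally finite $\bS_\ell(p)$-modules with all eigenvalues in $\Omega^\ell/\fS_\ell$.
\end{lem}
\begin{proof}
Put $Y_k=\sfq^{2y_k}$. This identifies the two operators $\pi$ and gives
\[
\mathsf T_k-\sfq^2=\frac{\sfq^{2d+2}-1}{\sfq^{2d}-1}\cdot\frac d{d+1}\,(s_k-1),\qquad d=y_k-y_{k+1}.
\]
The coefficient is holomorphic and invertible near each point of $\Omega^\ell$. So the two Hecke algebras coincide once their polynomial subalgebras are extended to germs at these points. This identifies their locally finite modules, and it preserves the subspace $eM$. The categories in the statement are the quotients by the modules with $eM=0$.
\end{proof}

\subsection{Affine Yangians}
\begin{dfn}
The \emph{affine Yangian} $\Y$ is generated by $x_i^\pm[f]$ and $h_i[f]$ for $i\in\hat I$, depending linearly on $f\in\C[v]$. Put $x^\pm_{i,m}=x_i^\pm[v^m]$, $h_{i,m}=h_i[v^m]$, and
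\[
x_i^\pm(u)=\sum_{m\ge0}x^\pm_{i,m}u^{-m-1},\qquad h_i(u)=1+\sum_{m\ge0}h_{i,m}u^{-m-1}.
\]
The relations are
\begin{gather}
\big[h_i[f],h_j[g]\big]=0,\qquad \big[x_i^+[f],x_j^-[g]\big]=\delta_{ij}h_i[fg],\label{Y1}\\
h_i(u)\,x_j^\pm[f]\,h_i(u)^{-1}=x_j^\pm\Big[\frac{u-v\pm\sfa_{ij}/2}{u-v\mp\sfa_{ij}/2}\,f\Big],\label{Y2}\\
\big[x_i^\pm[vf],x_j^\pm[g]\big]-\big[x_i^\pm[f],x_j^\pm[vg]\big]=\pm\frac{\sfa_{ij}}2\big(x_i^\pm[f]x_j^\pm[g]+x_j^\pm[g]x_i^\pm[f]\big),\label{Y3}\\
\big(\operatorname{ad}x_i^\pm[f]\big)^{1-\sfa_{ij}}x_j^\pm[g]=0\qquad(i\ne j).\label{Y4}
\end{gather}
\end{dfn}

Let $\Y^0$ be the subalgebra generated by the $h_{i,m}$. For $z\in\C$, the substitution $f(v)\mapsto f(v+z)$ defines the \emph{shift automorphism} of $\Y$. The algebra $\Y$ is $\Z$-graded, with $x_0^\pm[f]$ in degree $\pm1$ and all other generators in degree $0$. The $x_{i,0}^\pm$ define an action of the affine Lie algebra on every $\Y$-module.

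Filter $\Y$ by the degree of $f$, and put $\cO=\C[X^{\pm1},v]$. The leading terms of the relations define the toroidal Lie algebra
\[
\mathfrak t=(\g\otimes\cO)\oplus\Omega^1_\cO/d\cO,\qquad[\xi\otimes f,\xi'\otimes g]=[\xi,\xi']\otimes fg+(\xi,\xi')\,g\,df,
\]
see \cite{MRY90} and \cite[Section 4]{GRW19}. So there is a surjection $U(\mathfrak t)\to\gr\Y$.

A $\Y$-module is \emph{bounded} if the $h_{i,0}$ act semisimply with finitely many joint eigenvalues, called weights. Such a module is integrable, so its weights form a finite $\hat W$-stable set. Hence they have level zero, and we regard them as elements of $P$.

For dominant $\la\in P$, let $\Pi_\la$ be the set of weights of the simple $\g$-module of highest weight $\la$. Let $\sC_\la$ be the category of bounded modules with weights in $\Pi_\la$. These are the modules over the quotient $\sA_\la$ of $\Y$ by all polynomials in the $h_{i,0}$ that vanish on $\Pi_\la$. Let $1_\la\in\sA_\la$ be the projector onto the weight $\la$, and set
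\[
\sB_\la=1_\la\sA_\la1_\la,\qquad \cO_\la=\bigotimes_{i\in I}\big(\cO^{\otimes\la_i}\big)^{\fS_{\la_i}}.
\]

The \emph{global Weyl module} $W(\la)$ is the largest integrable $\g\otimes\cO$-module generated by a vector of weight $\la$ killed by $\mathfrak n^+\otimes\cO$. We use the following results of \cite{FL04,CFK10}. The weight space $W(\la)_\la$ is the quotient algebra $\cO_\la$ of $U(\mathfrak h\otimes\cO)$, in which $h_i\otimes f$ becomes the sum of the $\la_i$ copies of $f$ in the $i$-th factor. Moreover, $W(\la)$ is a finitely generated right $\cO_\la$-module.

\begin{prop}\label{prop:upper}
\emph{(1)} If $\la$ is a maximal weight of a bounded module $M$, then $\Y M_\la\in\sC_\la$.

\emph{(2)} If $\la$ is admissible, then $U(\mathfrak h\otimes\cO)\to\gr\sB_\la$ induces a surjection $\cO_\la\to\gr\sB_\la$. Moreover, $\sA_\la1_\la$ and $1_\la\sA_\la$ are finitely generated over $\sB_\la$.
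\end{prop}
\begin{proof}
(1) The $\mathfrak t$-module $\gr(\Y M_\la)$ is generated by vectors of weight $\la$ killed by $\mathfrak n^+\otimes\cO$. So its weights are at most $\la$. They are stable under the Weyl group, and hence lie in $\Pi_\la$.

(2) Choose $j\in I$ with $\la_j=0$. Since $\la\pm\alpha_j\notin\Pi_\la$, the generator of $\gr(\sA_\la1_\la)$ is killed by $\g_{\pm\alpha_j}\otimes\cO$. Taking brackets, we see that it is killed by $h_j\otimes\cO$ and by the centre $\Omega^1_\cO/d\cO$. So $\gr(\sA_\la1_\la)$ is a quotient of $W(\la)$. This gives the claims on $\sB_\la$ and $\sA_\la1_\la$. For $1_\la\sA_\la$, use the anti-involution exchanging $x_i^+[f]$ and $x_i^-[f]$.
\end{proof}

\begin{lem}\label{lem:eigen}
If $\sB_\la\neq0$, then some module in $\sC_\la$ contains a joint eigenvector of $\Y^0$ of weight $\la$.
\end{lem}
\begin{proof}
By Zorn's lemma, choose an ideal $\mathfrak m\subset\Y^0$ maximal among those with $N=\sB_\la/\sB_\la\mathfrak m\ne0$. Suppose that $z\in\Y^0$ does not lie in $\C+\mathfrak m$. Then $N(z-c)=N$ for every $c\in\C$. Choose $b_c\in N$ with $b_c(z-c)=\bar1$. As $N$ has countable dimension, the $b_c$ are linearly dependent. Multiplying a linear relation by the corresponding factors $z-c$ gives $\bar1F(z)=0$ for a nonzero polynomial $F$. Then $N=NF(z)=0$, a contradiction. So $\mathfrak m$ has codimension one, and $\sA_\la1_\la/\sA_\la1_\la\mathfrak m$ is the required module.
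\end{proof}

\subsection{Basics about $\ell$-weights}
Let $\Bbbk=\bigoplus_{c\in\C}\Z t^c$ be the group ring of $\C$. Put $q=t^{1/2}$ and $[k]=(q^k-q^{-k})/(q-q^{-1})$. Here $q$ is a formal symbol, unlike $\sfq$. For $U\in\Bbbk$, let $|U|$ be the sum of its coefficients, and write $U\ge0$ if they are all nonnegative.

Let $\cP=\Bbbk^{\hat I}$, with coordinates $\psi_i$. We identify $\Psi\in\cP$ with the character
\[
h_i(u)\longmapsto\prod_c\Big(\frac{u-c+1/2}{u-c-1/2}\Big)^{n_c},\qquad\text{where }\psi_i(\Psi)=\sum_cn_ct^c,
\]
of $\Y^0$. Its weight is $h_{i,0}\mapsto|\psi_i(\Psi)|$. The shift by $z$ multiplies $\Psi$ by $t^z$. Define $A_j\in\cP$ by $\psi_i(A_j)=[\sfa_{ij}]$.

Let $\Y_i$ be generated by $\Y^0$ and the $x_i^\pm[f]$. We recall the rank one theory, see \cite{CP90,GTL16}. Every $U\ge0$ is uniquely a sum of strings $t^c+t^{c+1}+\dots+t^{c+k}$ in general position. Let $\cS(U)$ be the set of sums of one final segment, possibly empty, from each string. A simple finite-dimensional $\Y_i$-module with highest $\ell$-weight $\Psi$ has $\psi_i(\Psi)\ge0$, and its $\ell$-weights are
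\begin{equation}\label{eq:string}
\Psi-qSA_i,\qquad S\in\cS(\psi_i(\Psi)).
\end{equation}

A $\Y$-module is \emph{locally finite} if $\Y^0$ acts locally finitely. By \eqref{Y2}, $x_{i,m}^\pm\in\Y^0x_{i,0}^\pm\Y^0$. So in a bounded locally finite module $M$, each vector generates a finite-dimensional module over the algebra generated by any two of the $\Y_i$. Hence $M=\bigoplus_{\Psi\in\cP}M_\Psi$ is a sum of generalized eigenspaces, and the $\Psi$ that occur are its \emph{$\ell$-weights}.

The currents act on each vector of $M$ by rational functions, and the polar part of $x_i^\pm(u)$ at $c$ maps $M_\Psi$ to $M_{\Psi\pm t^cA_i}$. We have $x_i^\pm[f]=\sum_c\Res_{u=c}f(u)x_i^\pm(u)$, and likewise for $h_i[f]$. On a given vector, this involves only finitely many jets of $f$. So we may take for $f$ any family of holomorphic germs at the poles, and \eqref{Y1}--\eqref{Y4} remain true. The same remarks apply to integrable modules in category $\mathcal O$.

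Call a set $\cZ\subset\cP$ \emph{saturated} if it has finitely many weights and, for each $i\in\hat I$, is a union of sets \eqref{eq:string}. Its weights are then $\hat W$-stable, hence of level zero. The $\ell$-weights of a bounded locally finite module form a saturated set.

Following \cite{Cha02}, put $T_i^{\pm1}\Psi=\Psi-q^{\pm1}\psi_i(\Psi)A_i$. For any two operators $T=1-qA\psi$ and $T'=1-qA'\psi'$ with $\psi(A)=\psi'(A')=[2]$, one has
\begin{equation}\label{eq:braid}
TT'T-T'TT'=q^2\big(1-\psi(A')\psi'(A)\big)(T'-T).
\end{equation}
So the $T_i$ satisfy the braid relations, and $T_w$ is defined for $w\in\hat W$. For dominant $\beta\in Q$ we write $\Theta_\beta=T_{w_\beta}$.

\begin{lem}\label{lem:transport}
Let $\cZ$ be a saturated set, or the set of eigenvalues in $\cP$ of joint eigenvectors in a bounded module $M$. Let $\Pi$ be the set of weights of $\cZ$, respectively of $M$. Let $\Psi\in\cZ$ have weight $\mu$.

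\emph{(1)} If $\mu+\bar\alpha_i\notin\Pi$, then $\psi_i(\Psi)\ge0$ and $T_i\Psi\in\cZ$.

\emph{(2)} If $\mu+\bar\gamma\notin\Pi$ for all $\gamma\in\Inv(w)$, then $T_w\Psi\in\cZ$.
\end{lem}
\begin{proof}
In the first case, $\Psi$ is the highest element of a set \eqref{eq:string}, whose lowest element is $T_i\Psi$. In the second case, the eigenvector generates a highest weight $\Y_i$-module. This module is finite-dimensional, since its associated graded is a quotient of a local Weyl module of $\mathfrak{sl}_2[v]$. Its lowest weight space is a line with eigenvalue $T_i\Psi$. This proves (1), and (2) follows by induction on the length of $w$.
\end{proof}

Call $\Psi\in\cP$ \emph{extremal} if its weight has level zero and $\psi_j(\Theta_\beta\Psi)\ge0$ for all $j\in I$ and all dominant $\beta\in Q$.

\begin{cor}\label{cor:extremal}
An element of maximal weight in a saturated set is extremal. So is the eigenvalue of a joint eigenvector of maximal weight in a bounded module.
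\end{cor}
\begin{proof}
The eigenvector is a highest vector for $\Y_i$ when $i\in I$, and a lowest vector for $\Y_0$. So its eigenvalue lies in $\cP$. Now apply Lemma \ref{lem:transport} and \eqref{eq:inv}, noting that $w_\beta$ fixes the weight.
\end{proof}

\section{Schur-Weyl duality in types D and E}
\subsection{The affine Yangian case}
For admissible $\la$, put
\[
\bS_\la=\bigotimes_{a\in J}\bS_{\la_a}(p_a),\qquad\ddot\bS_\la=\bigotimes_{a\in J}\ddot\bS_{\la_a}(\sfq^{2p_a}).
\]
Write $y_{a,k}$ and $D_a^\pm$ for the variables and the operators $D^\pm$ of the $a$-th factor of $\bS_\la$.

\begin{thm}\label{thm:main}
Let $\la\in P$ be dominant.
\begin{enumerate}
\item If $\la$ is not admissible, then $\sB_\la=0$.
\item If $\la$ is admissible, then there is an isomorphism $\sB_\la\cong\bS_\la$ such that, for $a\in J$,
\[
h_a(u)\longmapsto\prod_{k=1}^{\la_a}\frac{u-y_{a,k}+1/2}{u-y_{a,k}-1/2},\qquad h_a\otimes X^{\pm1}\longmapsto D_a^\pm.
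\]
\end{enumerate}
\end{thm}

Thus $\sA_\la1_\la$ is a $(\Y,\bS_\la)$-bimodule. It replaces the tensor space of type A, and it defines the \emph{Schur-Weyl functor}
\[
\sF_\la(N)=\sA_\la1_\la\otimes_{\bS_\la}N.
\]
Let $L_\la(N)$ be the quotient of $\sF_\la(N)$ by its largest submodule with zero $\la$-weight space. Let $\sC_{<\la}\subset\sC_\la$ consist of the modules with $M_\la=0$.

\begin{cor}\label{cor:main}
For admissible $\la$, the functor $\sF_\la$ is fully faithful. It induces an equivalence from the category of $\bS_\la$-modules to $\sC_\la/\sC_{<\la}$, with inverse $M\mapsto M_\la$. The simple bounded $\Y$-modules are, without repetition, the $L_\la(N)$ with $\la$ admissible and $N$ a simple $\bS_\la$-module.
\end{cor}
\begin{proof}
Apply the general theory of an idempotent in a ring to $1_\la\in\sA_\la$. By Proposition \ref{prop:upper}(1), a simple bounded module lies in $\sC_\la$ but not in $\sC_{<\la}$ for a unique $\la$.
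\end{proof}

\begin{eg}
Let $\g=\mathfrak{so}_{2r}$. Then $\sC_{\ell\omega_1}$ consists of the modules whose weights occur in $(\C^{2r})^{\otimes\ell}$. These are the analogues of the modules of level $\ell$ in \cite{VV96,Lu21}. For $2\le\ell\le r-3$, the admissible weights below $\ell\omega_1$ are $(\ell-2)\omega_1,(\ell-4)\omega_1,\dots$. So modules of level $\ell$, modulo those of level $\ell-2$, are equivalent to $\bS_\ell(r-2)$-modules.
\end{eg}

\subsection{The quantum toroidal case}
Let $\sE$ be the quantum toroidal algebra of $\g$ with parameter $\sfq$ and central element $C=1$ \cite{GKV95}. It is the quantum loop algebra of the matrix $(\sfa_{ij})_{i,j\in\hat I}$, with Drinfeld currents $E_i(z)$, $F_i(z)$, $K_i^\pm(z)$. Let $\sC_\la^\sfq$ be the category of type one weight modules over $\sE$, with weights in $\Pi_\la$, on which the algebra generated by the modes of the $K_i^\pm(z)$ acts locally finitely. Define $\sC_{<\la}^\sfq$ as before.

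\begin{thm}\label{thm:toroidal}
Suppose that $\sfq$ is not a root of unity. If $\la$ is not admissible, then $\sC^\sfq_\la=\sC^\sfq_{<\la}$. If $\la$ is admissible, then $\sC^\sfq_\la/\sC^\sfq_{<\la}$ is equivalent to the category of locally finite $\ddot\bS_\la$-modules.
\end{thm}

\begin{rem}
Theorem \ref{thm:main} needs no local finiteness. For $\sE$, we do not treat modules that fail to be locally finite.
\end{rem}

\begin{rem}
The assumption $r\ge5$ is used only in Proposition \ref{prop:upper}(2), to find a node with $\la_j=0$. So both theorems also hold in type $D_4$ for non-regular $\la$. We do not treat regular $\la$ in that type.
\end{rem}

\section{Proof of the main results}
\subsection{Explicit action of the translations}
Let $\mathbb F=\mathbb Q(q^{1/12})$ and $E=\mathbb F^{\hat I}$. The $A_i$ form a basis of $E$, and the $T_i$ act on $E$. Put $\kappa=q-q^{-1}$. For an end node $a$ and $0\le k<p_a$, define a character of $P$ by
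\[
\chi_{a,k}(\beta)=t^{(\beta,\,(k+1)\omega_{a,k}-k\omega_{a,k+1})},\qquad\omega_{a,p_a}:=0.
\]
The character $\chi_o:=\chi_{a,0}$ does not depend on $a$. For $k\ge1$ we have
\begin{equation}\label{eq:ratio}
\chi_{a,k}(\beta)=t^{k\beta_{a,k}}\chi_{a,k-1}(\beta).
\end{equation}

\begin{lem}\label{lem:model}
There is a basis $\epsilon$, $e_o$, $e_{a,k}$ $(1\le k<p_a)$ of $E$ with the following properties. Write $\Psi=G\epsilon+F_oe_o+\sum F_{a,k}e_{a,k}$ and $F_{a,0}=F_o$. Then, for $k\ge1$ and dominant $\beta\in Q$,
\begin{gather*}
\psi_o(\Psi)=G,\qquad\psi_{a,k}(\Psi)=(F_{a,k}-F_{a,k-1})/[k],\\
A_o=[2]\epsilon+e_o,\qquad A_{a,1}=[2]e_{a,1}-\epsilon,\qquad A_{a,k}=[k+1]e_{a,k}-[k-1]e_{a,k-1}\quad(k\ge2),\\
\Theta_\beta\epsilon=\chi_o(\beta)\epsilon,\qquad\Theta_\beta e_o=\chi_o(\beta)(e_o+\kappa\beta_o\epsilon),\qquad\Theta_\beta e_{a,k}=\chi_{a,k}(\beta)e_{a,k}.
\end{gather*}
\end{lem}
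\begin{proof}
Let $E'$ be a vector space with such a basis. It has dimension $|\hat I|$. Use the formulas to define $\psi_j$, $A_j$ and $T_j$ on $E'$ for $j\in I$, and an action $\beta\mapsto\Theta_\beta$ of $P$. Then $\psi_i(A_j)=[\sfa_{ij}]$, so the $T_j$ satisfy the braid relations. The remaining relations in the Bernstein presentation of the extended affine braid group \cite[Section 3.3]{Mac03} are
\[
T_j\Theta_\beta=\Theta_\beta T_j\quad(\beta_j=0),\qquad T_j^{-1}\Theta_\beta=\Theta_{\beta-\alpha_j}T_j\quad(\beta_j=1).
\]
The first holds because $\Theta_\beta$ then scales $A_j$ and $\psi_j$ by the same factor. For the second, we list the common value of the two sides, dropping the index $a$. We divide by $\chi_{a,k-1}(\beta)$ if $j=(a,k)$ with $k\ge1$, and by $\chi_o(\beta)$ if $j=o$.
\begin{align*}
k\ge2:&\quad e_k\mapsto\frac{q^{2k-1}[k-1]e_{k-1}-q^{k-1}e_k}{[k]}, && e_{k-1}\mapsto\frac{q^{k-1}e_{k-1}+q^{-1}[k+1]e_k}{[k]},\\
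k=1:&\quad e_1\mapsto q\epsilon-e_1, && e_o\mapsto e_o+q^{-1}[2]e_1+(\kappa\beta_o-q^{-1})\epsilon,\\
j=o:&\quad e_o\mapsto t^{-1}(e_o-\kappa\epsilon), && \epsilon\mapsto-t^{-1}\epsilon-q^{-1}e_o.
\end{align*}
On every other basis vector both sides agree with $\Theta_\beta$. So the affine braid group acts on $E'$, and $T_{w_\beta}=\Theta_\beta$ for dominant $\beta\in Q$.

The generator $T_0$ is conjugate to the other generators, so it acts on $E'$ as $1-qA_0\psi_0$ with $\psi_0(A_0)=[2]$. It differs from every $T_j$ with $j\in I$, because these all fix $e_o+\sum e_{a,k}$ while $\Theta_{\alpha_o}$ does not. If $\sfa_{0j}=0$, commutativity therefore forces $\psi_0(A_j)=\psi_j(A_0)=0$. For the unique neighbour $j$ of $0$, \eqref{eq:braid} gives $\psi_0(A_j)\psi_j(A_0)=1$. After rescaling $A_0$ and $\psi_0$, we have $\psi_i(A_j)=[\sfa_{ij}]$ for all $i,j\in\hat I$. This matrix is invertible, so matching the vectors $A_i$ identifies $E'$ with $E$.
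\end{proof}

Put $\Psi_o=\epsilon$, and $\Psi_a=[p_a-1]e_{a,p_a-1}$ for an end node $a$. For all $a\in J$ we then have
\begin{equation}\label{eq:particle}
\psi_j(\Psi_a)=\delta_{ja}\quad(j\in I),\qquad\Theta_\beta\Psi_a=t^{p_a(\beta,\omega_a)}\Psi_a.
\end{equation}

\begin{prop}\label{prop:extremal}
Every extremal element of $\cP$ has the form $\sum_{a\in J}U_a\Psi_a$ with $U_a\ge0$. In particular, its weight is admissible.
\end{prop}
\begin{proof}
Separate the exponents of $t$ into cosets of $\frac12\Z$. Each component $\Psi$ satisfies $\psi_j(\Theta_\beta\Psi)\ge0$ for $j\in I$, with $|\psi_j(\Theta_\beta\Psi)|$ bounded independently of $\beta$. After a shift we may assume that $\Psi\in E$. Take $\beta=2m\rho$, so that every $\beta_j$ equals $2m$, and let $m\to\infty$.

Up to a power of $t$, we have $\psi_o(\Theta_\beta\Psi)=G+2m\kappa F_o$. Its coefficients are bounded, so $F_o=0$. By \eqref{eq:ratio}, again up to a power of $t$,
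\[
\psi_{a,k}(\Theta_\beta\Psi)=t^{2km}\frac{F_{a,k}}{[k]}-\frac{F_{a,k-1}}{[k]}.
\]
Expand both fractions as Laurent series at $q=0$. In the limit, $-F_{a,k-1}/[k]$ has nonnegative integer coefficients with bounded sum, so it is a Laurent polynomial. Then $F_{a,k}/[k]$ is also a Laurent polynomial, and taking $m$ large shows that it is nonnegative.

For $1\le k\le p_a-2$ we have found that $F_{a,k}/[k]\ge0$ and $-F_{a,k}/[k+1]\ge0$. Hence $F_{a,k}=0$. The remaining terms of $\Psi$ have the stated form.
\end{proof}

We need two more computations in $E$. Let the bar denote $q\mapsto q^{-1}$. For $\Phi=\sum c_iA_i$ put
\[
\langle\Phi,\Psi\rangle=\sum_{i\in\hat I}\bar c_i\,\psi_i(\Psi),\qquad\den\Phi=\lim_{t\to1}(1-t)c_0.
\]

\begin{lem}\label{lem:form}
\emph{(1)} For $a,b\in J$ we have $\langle\Psi_a,\Psi_b\rangle=\delta_{ab}[p_a-1]/[p_a]$.

\emph{(2)} If $U\Psi_a$ lies in $\Z[q^{\pm1}]^{\hat I}$ and has level zero, then $\den(U\Psi_a)=|U|/p_a$.
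\end{lem}
\begin{proof}
(1) The form is Hermitian and the $T_i$ preserve it. The vectors $\epsilon$ and $e_{a,k}$ are eigenvectors of the $\Theta_\beta$ with distinct characters, so they are pairwise orthogonal. The equality $\langle\Theta_\beta e_o,\Theta_\beta\epsilon\rangle=\langle e_o,\epsilon\rangle$ gives $\langle\epsilon,\epsilon\rangle=0$. For an end node $a$ we have $1=\langle A_a,\Psi_a\rangle=[p_a]\langle e_{a,p_a-1},\Psi_a\rangle$.

(2) Let $\Psi=U\Psi_a$, of weight $\mu=|U|\omega_a$. Applying the factors of $\Theta_\beta$ one at a time gives $\Psi-\Theta_\beta\Psi=\sum d_iA_i$, with $d_i\in\Z[q^{\pm1}]$ and $\sum|d_i|\alpha_i=(\beta,\mu)\delta$. The left side equals $(1-t^{p_a(\beta,\omega_a)})\Psi$. Compare the coefficients of $A_0$ as $t\to1$.
\end{proof}

\subsection{The fundamental modules}
\begin{prop}\label{prop:exist}
For every $a\in J$ we have $\sB_{\omega_a}\ne0$.
\end{prop}
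\begin{proof}
Let $\Gamma\subset SL_2(\C)$ be the finite group with McKay graph $\hat I$. Let $\rho_i$ be its simple modules, with $\rho_0$ trivial. Put $p=p_a$. There is a $\Gamma$-orbit $O\subset\mathbb P^1$ with stabilizers of order $2p$. It is an exceptional orbit if $a\neq o$, and a generic orbit if $a=o$. Let $n=|O|$.

\smallskip
\emph{Step 1: the basic module.}
Let $R=\bigoplus R_k$ be the polynomial ring of $\C^2$. The $\Gamma$-stable ideals of finite codimension in $R$ form the quiver variety with one-dimensional framing at the node $0$ \cite{Nak99}. Its $\C^\times$-fixed locus $\fL$ consists of the homogeneous ideals $\fa$, and is a disjoint union of projective varieties. By \cite{Var00} and localization to fixed points, as in \cite{Nak01}, the space $L=H_*(\fL,\C)$ is an integrable $\Y$-module in category $\mathcal O$. We use two properties of this action.

First, $h_i(u)$ acts by cap product with
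\begin{equation}\label{eq:chern}
\prod_k\prod_\xi\frac{u-\xi-k/2+1/2}{u-\xi-k/2-1/2},
\end{equation}
where $\xi$ runs over the suitably normalized Chern roots of the virtual bundle
\begin{equation}\label{eq:koszul}
\operatorname{Hom}_\Gamma(\rho_i,\ \fa_k-R_1\otimes\fa_{k-1}+\fa_{k-2}).
\end{equation}
Second, the poles of $x_i^\pm(u)$ lie at the points $c_k=(k+1)/2$. The polar part at $c_k$ acts by convolution with classes supported on the nested pairs of ideals whose quotient is $\rho_i$ in degree $k$.

\smallskip
\emph{Step 2: lattices.}
Let $g\in R_n$ be a nonzero form vanishing on $O$. Let $\sfM=\bigoplus_{k\in\Z}\sfM_k$ be the ring of functions on the punctured cone over $O$. Then $\sfM_k=(R/gR)_k$ for $k\ge n-1$, and $\sfM^\Gamma=\C[\varpi^{\pm1}]$ for a unit $\varpi$ of degree $2p$.

A \emph{lattice} is a nonzero graded $\Gamma$-stable $R$-submodule $\sfN\subset\sfM$ that has a lowest degree $k_0$. Then $\sfN_k=\sfM_k$ for $k\ge k_0+n-1$. To see this, multiply by a form vanishing on all but one point of $O$, and use the transitivity of $\Gamma$. Define
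\[
\Psi_\sfN=\sum_{i,k}[\sfN_k:\rho_i]\,q^{k+1}A_i,\qquad\text{so that}\qquad\psi_i(\Psi_\sfN)=\sum_k[\sfN_k-R_1\otimes\sfN_{k-1}+\sfN_{k-2}:\rho_i]\,q^k.
\]
The Koszul complex of $\sfM$ is exact, so only $k_0\le k\le k_0+n$ contribute to the last sum. We record the consequences.
\begin{enumerate}
\item[(a)] Each $\Psi_\sfN$ lies in $\Z[q^{\pm1}]^{\hat I}$, and the exponents of $q$ in it lie in an interval of length $n$.
\item[(b)] We have $\Psi_{\varpi\sfN}=t^p\Psi_\sfN$. Up to powers of $t^p$ there are finitely many $\Psi_\sfN$.
\item[(c)] We have $\den\Psi_\sfN=1/p$.
\end{enumerate}

Let $\fL^g\subset\fL$ be the closed subset where $\fa_k=(gR)_k$ for all $k\le n$. The map $\fa\mapsto\fa/gR$ identifies $\fL^g$ with the set of lattices with $k_0>n$. Let $L^g$ be the image of $H_*(\fL^g)$ in $L$. Then $L^g=\bigoplus_\Psi L^g_\Psi$, where $L_\Psi^g$ comes from the lattices with $\Psi_\sfN=\Psi$. If there is such a lattice, then $L_\Psi^g\ne0$, since it contains the class of a point.

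On $\fL^g$, the bundle \eqref{eq:koszul} is the sum of the contribution of $\sfN$ and that of $gR$. The latter is the constant line $\C g$ in degree $n$. So on $L^g$ we have $h_i(u)=\phi_i(u)\bar h_i(u)$, where $\bar h_i(u)$ is given by \eqref{eq:chern} for $\sfN$, and $\phi_i$ is the scalar function
\[
\phi_i(u)=\frac{u-c_{n-2}}{u-c_n}\quad\text{if }\rho_i\cong\C g,\qquad\phi_i(u)=1\quad\text{otherwise}.
\]

\smallskip
\emph{Step 3: the limit.}
Let $\eta$ be the family of germs equal to $1$ at the $c_k$ with $k>n$, and to $0$ at all other points. Define operators on $L$ by
\[
\bar x_i^+[f]=x_i^+[\eta f],\qquad\bar x_i^-[f]=x_i^-[\eta f/\phi_i],\qquad\bar h_i(u)=h_i(u)/\phi_i(u).
\]
They preserve $L^g$, because the correspondences involved do not change $\fa_k$ for $k\le n$. They satisfy \eqref{Y2}--\eqref{Y4}, and the $\bar h_i(u)$ commute. Moreover,
\[
\big[\bar x_i^+[f],\bar x_j^-[f']\big]=\delta_{ij}\sum_{k>n}\Res_{u=c_k}f(u)f'(u)\bar h_i(u).
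\]
This is \eqref{Y1} on $L_\Psi^g$ as soon as $k_0\ge n+3$, since all poles of $\bar h_i(u)$ then occur in the sum.

For $K\ge0$, shift these operators by $-pK$. For $\Psi$ of the form $\Psi_\sfN$, put
\[
V_\Psi=\prod_{K\ge0}L^g_{t^{pK}\Psi}\Big/\bigoplus_{K\ge0}L^g_{t^{pK}\Psi},\qquad V=\bigoplus_\Psi V_\Psi,
\]
and let the $K$-th shifted operators act on the $K$-th components. Changing a lattice in one degree changes $k_0$ by at most $n$. So each generator maps $V_\Psi$ into finitely many $V_{\Psi'}$ and acts on $V$. On a given $V_\Psi$, each relation holds for all large $K$. Hence $V$ is a nonzero $\Y$-module, and it is bounded by (b).

Multiplication by $\varpi$ identifies the varieties of lattices for different large $K$, together with their bundles. So one ideal of finite codimension in $\Y^0$, supported at $\Psi$, kills $V_\Psi$. Thus $V$ is locally finite, and its $\ell$-weights are the $\Psi_\sfN$.

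\smallskip
\emph{Step 4: the highest weight.}
Let $\la$ be a maximal weight of $V$. Let $\cZ$ be the set of $\ell$-weights of $\Y V_\la\in\sC_\la$, and let $\Psi\in\cZ$ have weight $\la$. By Corollary \ref{cor:extremal} and Proposition \ref{prop:extremal}, $\Psi=\sum_bU_b\Psi_b$ with $U_b\ge0$. By Lemma \ref{lem:transport}, $\cZ$ contains
\[
\Theta_\beta\Psi=\sum_bt^{p_b(\beta,\omega_b)}U_b\Psi_b
\]
for every dominant $\beta\in Q$. By (a), only one $U_b$ can be nonzero. So $\Psi=U\Psi_b$ and $\la=\ell\omega_b$ with $\ell=|U|$. By (c) and Lemma \ref{lem:form}(2), we have $p_b=\ell p$.

Suppose that $\ell\ge2$. Then $p_b\ge2$. Write $U=t^y+U'$, where $y$ is the largest exponent in $U$. Since $t^y\in\cS(U)$, the set $\cZ$ contains
\[
\Psi'=\Psi-qt^yA_b=t^y\,T_b\Psi_b+U'\Psi_b,
\]
of weight $\la-\alpha_b$. Choose a dominant $\beta\in Q$ with $\beta_b=1$. For instance, take $\beta=12\sum_{j\ne b}\omega_j-\alpha_{b'}$ with $b'$ adjacent to $b$. Put $m=p_b(\beta,\omega_b)$ and $w=w_\beta s_b$, so that $T_w=\Theta_\beta T_b^{-1}=T_b\Theta_{\beta-\alpha_b}$. By \eqref{eq:inv}, every $\gamma\in\Inv(w)$ has $\bar\gamma>0$ and $\bar\gamma\ne\alpha_b$. So $\la-\alpha_b+\bar\gamma\notin\Pi_\la$, and $\cZ$ contains
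\[
\Psi''=T_w\Psi'=t^m\big(t^y\Psi_b+t^{-p_b}U'\,T_b\Psi_b\big),\qquad\psi_b(\Psi'')=t^m\big(t^y-t^{1-p_b}U'\big).
\]
This element has weight $\la-(\ell-1)\alpha_b$. There is no cancellation in $\psi_b(\Psi'')$, since $p_b\ge2$.

By saturation, $\Psi''=\Psi^+-qSA_b$ with $\Psi^+\in\cZ$ and $0\le S\le\psi_b(\Psi^+)$. Then $\psi_b(\Psi'')=(\psi_b(\Psi^+)-S)-tS$, which forces $S\ge t^{m-p_b}U'$. The weight of $\Psi^+$ is at most $\la$, so $|S|\le\ell-1$ and equality holds. Therefore
\[
\Psi^+=t^m\big(t^y+t^{-p_b}U'\big)\Psi_b.
\]
This again has weight $\la$, and its exponents are more widely spread than those of $\Psi$. Iterating contradicts (a).

Hence $\ell=1$, $p_b=p_a$ and $\sB_{\omega_b}\ne0$. If $b\ne a$, then a diagram automorphism fixing $0$ exchanges $a$ and $b$. This completes the proof.
\end{proof}

\begin{cor}\label{cor:Va}
For $a\in J$ there is a $\Z$-graded module $V_a\in\sC_{\omega_a}$ with finite-dimensional graded pieces and the following properties. Its $\omega_a$-weight space has a basis $\xi_m$, $m\in\Z$. The vector $\xi_m$ has degree $-m$ and $\ell$-weight $t^{p_am}\Psi_a$, and $(h_b\otimes X^k)\xi_m=\delta_{ab}\,\xi_{m-k}$ for $b\in I$, $k\in\Z$.
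\end{cor}
\begin{proof}
Put $\sB=\sB_{\omega_a}\neq0$. By Proposition \ref{prop:upper}(2), $\gr\sB$ is a quotient of $\cO$. So in $\sB$ we have $h_b\otimes X^k=\delta_{ab}(h_a\otimes X)^k$, with $h_a\otimes X$ invertible of degree one. The degree zero part $\sB^0$ is generated by $h_{a,1}$. Choose a character of $\sB^0$ and let $V_a=\sA_{\omega_a}1_{\omega_a}\otimes_{\sB^0}\C$. The vectors $\xi_m=(h_a\otimes X)^{-m}\otimes1$ are a basis of the top weight space. The graded pieces are finite-dimensional, since $\sA_{\omega_a}1_{\omega_a}$ is finitely generated over $\sB$.

By Proposition \ref{prop:extremal}, $\xi_m$ has $\ell$-weight $t^{y_m}\Psi_a$ for some $y_m\in\C$. After a shift, $y_0=0$. Since $\xi_m$ has degree $-m$, we have $(1-t^{y_m})\Psi_a=\sum d_iA_i$ with $d_i\in\Bbbk$ and $|d_0|=m$. Now $\den\Psi_a=1/p_a\ne0$, so $\Psi_a\notin\sum\Bbbk A_i$. This forces $y_m\in\frac12\Z$. Letting $t\to1$ gives $m=y_m/p_a$.
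\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We first see how rescaling the currents affects matrix coefficients.

\begin{lem}\label{lem:rescale}
Let $\xi,\xi'$ be joint eigenvectors in a bounded locally finite module. Suppose that $Z\xi=\xi'$, where $Z$ is a noncommutative polynomial in the $x_{i,0}^\pm$ with a fixed sign. Write the $\ell$-weight of $\xi'$ minus that of $\xi$ as $\pm\sum n_{i,c}t^cA_i$. Let $\phi_i$ be families of invertible germs, and let $Z^\phi$ be obtained by substituting $x_i^\pm[\phi_i]$ for $x_{i,0}^\pm$. Then
\[
Z^\phi\xi=\prod_{i,c}\phi_i(c)^{n_{i,c}}\,\xi'.
\]
\end{lem}
\begin{proof}
For polynomials $F_i$, let $H$ be the coefficient of $u^{-1}$ in $\sum_iF_i(u)\log h_i(u)$. By \eqref{Y2},
\[
\big[H,x_j^\pm[f]\big]=\pm x_j^\pm[g_jf],\qquad g_j(v)=\sum_i\int_{-\sfa_{ij}/2}^{\sfa_{ij}/2}F_i(v+s)\,ds.
\]
The eigenvalue of $H$ is additive in the $\ell$-weight, and equals $g_j(c)$ on $t^cA_j$. The map $(F_i)\mapsto(g_j)$ is the matrix $\big(2\sinh(\sfa_{ij}\partial/2)/\partial\big)$, where $\partial=d/dv$. Its determinant is a nonzero power series in $\partial$, so the map is surjective on $\C[v]^{\hat I}$. Choose $g_j$ to agree with a logarithm of $\phi_j$ to high order at the finitely many relevant points. Then $Z^\phi\xi=e^{\pm H}Ze^{\mp H}\xi$, which gives the formula.
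\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (1) follows from Lemma \ref{lem:eigen}, Corollary \ref{cor:extremal} and Proposition \ref{prop:extremal}.

For part (2), write $\la=\omega_{a_1}+\dots+\omega_{a_\ell}$ with $a_k\in J$. Let $\mathbb V=V_{a_1}\otimes\dots\otimes V_{a_\ell}$. A superscript $(k)$ denotes the action on the $k$-th factor, shifted by $z_k$. Take $z_1,\dots,z_\ell$ generic, so that the countable sets of zeros and poles belonging to different factors are disjoint. The Drinfeld tensor product is given by $h_i(u)=\prod_kh_i^{(k)}(u)$ and
\begin{equation}\label{eq:tensor}
x_i^+[f]=\sum_kx_i^{+(k)}\Big[f\prod_{l<k}h_i^{(l)}(v)\Big],\qquad x_i^-[f]=\sum_kx_i^{-(k)}\Big[f\prod_{l>k}h_i^{(l)}(v)\Big].
\end{equation}
By \cite[Section 4]{GTL17}, these formulas define a module whenever the factors are finite-dimensional modules over a Yangian of finite type, with disjoint sets of poles. Each relation of $\Y$ involves at most two nodes, and $V_a$ is a sum of finite-dimensional modules for any two nodes. So \eqref{eq:tensor} defines a $\Y$-module, and $\mathbb V\in\sC_\la$. Its matrix coefficients are rational in $z$, and we regard it as a module over $\C(z)=\C(z_1,\dots,z_\ell)$. Let $\varrho$ be the action of $\sB_\la$ on $\mathbb V_\la$.

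\smallskip
\emph{Step 1: symbols.}
Filter operators on $\mathbb V$ by the degree of their matrix coefficients. At $v=z_k+c$ with $k\neq l$, the operator $h_i^{(l)}(v)-1$ and its derivatives have negative degree. So $x_{i,m}^\pm$ acts as $\sum_kz_k^mx_{i,0}^{\pm(k)}$ plus terms of lower degree. Thus the action is filtered, and on symbols $\mathfrak t$ acts through the evaluations $v=z_k$.

The space $\mathbb V_\la$ has the basis $\xi(y)=\xi_{m_1}\otimes\dots\otimes\xi_{m_\ell}$, labelled by $y_k=z_k+p_{a_k}m_k$. Write $y^{\pm k}$ for the result of replacing $y_k$ by $y_k\pm p_{a_k}$, and put $\tau_k\xi(y)=\xi(y^{-k})$. By Corollary \ref{cor:Va}, the element $h_a\otimes X^jv^m$ acts on symbols by $\sum_{a_k=a}\tau_k^jz_k^m$. So the composite of $\cO_\la\twoheadrightarrow\gr\sB_\la$ with $\gr\varrho$ is the natural inclusion $\cO_\la\subset\C[\tau^{\pm1},z]$. Consequently
\begin{equation}\label{eq:symbols}
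\varrho\text{ is injective},\qquad\gr\varrho(\sB_\la)=\cO_\la.
\end{equation}

\smallskip
\emph{Step 2: the difference operators.}
The vector $\xi(y)$ has $\ell$-weight $\sum_kt^{y_k}\Psi_{a_k}$. This gives the stated formula for $h_a(u)$. It also shows that $\varrho(\Y^0)$ consists of all polynomials in $y$ that are symmetric in each group $\{y_k\mid a_k=a\}$.

Let $Z=h_a\otimes X^{-1}$. It is a polynomial in the $x_{i,0}^-$ of weight $-\delta$. Expand its action by \eqref{eq:tensor}. In a nonzero term, the weight of each factor drops by a nonnegative multiple of $\delta$, because the result lies in $\mathbb V_\la$. So all the generators act on a single factor $k$. The other factors only contribute the scalar functions $h_i^{(l)}(v)$.

By Lemma \ref{lem:rescale}, each $l>k$ contributes the image of
\[
\big\langle(1-t^p)t^{y_k}\Psi_{a_k},\ t^{y_l}\Psi_{a_l}\big\rangle=\delta_{a_k,a_l}\,t^{y_l-y_k}\big(t^{-1/2}-t^{1/2-p}\big),\qquad p=p_{a_k},
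\]
under the map $\sum n_st^s\mapsto\prod\big((s-\frac12)/(s+\frac12)\big)^{n_s}$. Here we used Lemma \ref{lem:form}(1) and put $\overline{t^c}=t^{-c}$. The contribution is $1$ if $a_k\ne a_l$. Otherwise it is $F(y_k-y_l)$, where
\[
F(d)=\varphi(d)\varphi(-d-p),\qquad\varphi(d)=\frac{d+1}d.
\]
The same argument applies to $h_a\otimes X$. Letting $k,l$ run over the indices of type $a$, we obtain
\begin{align*}
(h_a\otimes X^{-1})\,\xi(y)&=\sum_k\prod_{l>k}F(y_k-y_l)\ \xi(y^{+k}),\\
(h_a\otimes X)\,\xi(y)&=\sum_k\prod_{l<k}F(y_k-y_l-p)\ \xi(y^{-k}).
\end{align*}

For each pair $k<l$ of the same type, define $\gamma_{kl}$ on $z_k-z_l+p\Z$ by $\gamma_{kl}(z_k-z_l)=1$ and $\gamma_{kl}(d+p)=\varphi(d)\gamma_{kl}(d)$. Put $\xi'(y)=\prod\gamma_{kl}(y_k-y_l)\,\xi(y)$. The factors have leading term $1$, so symbols are unaffected. Using $F(-d-p)=F(d)$, we get
\begin{align*}
(h_a\otimes X^{-1})\,\xi'(y)&=\sum_k\prod_{l\ne k}\varphi(y_l-y_k-p)\ \xi'(y^{+k}),\\
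(h_a\otimes X)\,\xi'(y)&=\sum_k\prod_{l\ne k}\varphi(y_k-y_l-p)\ \xi'(y^{-k}).
\end{align*}
These are the formulas for $D_a^-$ and $D_a^+$ acting on the delta function at $y$.

\smallskip
\emph{Step 3: conclusion.}
Difference operators act faithfully on these delta functions, compatibly with degrees and symbols. By Step 2 and Lemma \ref{lem:gen}, $\varrho(\sB_\la)$ contains $\bS_\la$. By \eqref{eq:grS} and \eqref{eq:symbols}, the two algebras have the same symbols, all of nonnegative degree. So they are equal, and $\varrho$ is the required isomorphism.
\end{proof}

\subsection{Proof of Theorem \ref{thm:toroidal}}
Let $\sC_\la^\Omega\subset\sC_\la$ consist of the locally finite modules whose $\ell$-weights involve only powers $t^c$ with $c\in\Omega$.

\begin{lem}\label{lem:support}
Let $\la$ be admissible, and let $N$ be a locally finite $\bS_\la$-module whose eigenvalues have all coordinates in $\Omega$. Then $L_\la(N)\in\sC_\la^\Omega$.
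\end{lem}
\begin{proof}
We first prove local finiteness. Let $b_1,\dots,b_m$ generate $1_\la\sA_\la$ over $\sB_\la$. Then $\xi\mapsto(b_j\xi)_j$ embeds $L_\la(N)$ in $N^m$. Fix a finite sequence of nodes and signs, and let $\mathcal W$ be the span of all corresponding products $x_{i_1}^\pm[f_1]\cdots x_{i_k}^\pm[f_k]$. By \eqref{eq:tensor}, the elements of $b_j\mathcal W1_\la\subset\bS_\la$ involve only a fixed finite set of monomials in $\tau$. Passing to symbols shows that they lie in a finitely generated right $\varrho(\Y^0)$-module.

Hence $\mathcal WN_0$ is finite-dimensional for every finite-dimensional $\Y^0$-stable subspace $N_0\subset N$. It is $\Y^0$-stable by \eqref{Y2}. These spaces span $L_\la(N)$, which is therefore locally finite.

Now take a coset $z+\frac12\Z$ disjoint from $\Omega$. Let $\cZ$ be the set of components, in this coset, of the $\ell$-weights of $L_\la(N)$. It is saturated, because each string lies in a single coset. The $\ell$-weights of $N$ have zero component, and $N$ generates the module. So $\cZ\subset\sum\Bbbk A_i$.

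By Proposition \ref{prop:extremal}, an element of maximal weight in $t^{-z}\cZ$ has the form $\Phi=\sum U_a\Psi_a$ with $U_a\ge0$. Then $0=\den\Phi=\sum|U_a|/p_a$, so $\Phi=0$. The weights of $\cZ$ are stable under the Weyl group, so they all vanish. Every element of $\cZ$ then has maximal weight, and hence is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:toroidal}]
We use the main theorem of \cite{GTL16}, with the spectral variable rescaled by $\hbar$. For a Cartan matrix of finite type, it identifies the finite-dimensional Yangian modules whose $\ell$-weights are supported in $\Omega$ with the finite-dimensional type one modules over the quantum loop algebra. The identification preserves the underlying spaces and the weights. In both directions, the currents at a node $i$ are given by formulas involving only the currents at $i$, and the Cartan currents involve only Cartan currents.

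Modules in $\sC_\la^\Omega$ and in $\sC_\la^\sfq$ are sums of finite-dimensional modules for any two nodes. Every defining relation of $\Y$ and of $\sE$ involves at most two nodes. So the same formulas give an isomorphism of categories $\sC_\la^\Omega\cong\sC_\la^\sfq$. The first assertion now follows from Theorem \ref{thm:main}(1).

Let $\la$ be admissible. The category $\sC_\la^\Omega$ is closed under subquotients in $\sC_\la$. By Corollary \ref{cor:main}, the functor $M\mapsto M_\la$ is therefore fully faithful on its quotient by the modules with $M_\la=0$. By the formula for $h_a(u)$ and Lemma \ref{lem:support}, the essential image consists of the locally finite $\bS_\la$-modules with eigenvalues in $\Omega$. Lemma \ref{lem:exp}, applied to each tensor factor, identifies these with the locally finite $\ddot\bS_\la$-modules.
\end{proof}

\begin{thebibliography}{FJMM13}

\bibitem[Cha02]{Cha02} V. Chari, \emph{Braid group actions and tensor products}, Int. Math. Res. Not. (2002), no. 7, 357--382.

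\bibitem[CFK10]{CFK10} V. Chari, G. Fourier, T. Khandai, \emph{A categorical approach to Weyl modules}, Transform. Groups \textbf{15} (2010), 517--549.

\bibitem[CP90]{CP90} V. Chari, A. Pressley, \emph{Yangians and $R$-matrices}, Enseign. Math. \textbf{36} (1990), 267--302.

\bibitem[Che05]{Che05} I. Cherednik, \emph{Double affine Hecke algebras}, Cambridge Univ. Press, 2005.

\bibitem[FJMM13]{FJMM13} B. Feigin, M. Jimbo, T. Miwa, E. Mukhin, \emph{Representations of quantum toroidal $\mathfrak{gl}_n$}, J. Algebra \textbf{380} (2013), 78--108.

\bibitem[FL04]{FL04} B. Feigin, S. Loktev, \emph{Multi-dimensional Weyl modules and symmetric functions}, Comm. Math. Phys. \textbf{251} (2004), 427--445.

\bibitem[GTL16]{GTL16} S. Gautam, V. Toledano Laredo, \emph{Yangians, quantum loop algebras, and abelian difference equations}, J. Amer. Math. Soc. \textbf{29} (2016), 775--824.

\bibitem[GTL17]{GTL17} S. Gautam, V. Toledano Laredo, \emph{Meromorphic tensor equivalence for Yangians and quantum loop algebras}, Publ. Math. IH\'ES \textbf{125} (2017), 267--337.

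\bibitem[GKV95]{GKV95} V. Ginzburg, M. Kapranov, E. Vasserot, \emph{Langlands reciprocity for algebraic surfaces}, Math. Res. Lett. \textbf{2} (1995), 147--160.

\bibitem[Gua05]{Gua05} N. Guay, \emph{Cherednik algebras and Yangians}, Int. Math. Res. Not. (2005), no. 57, 3551--3593.

\bibitem[Gua07]{Gua07} N. Guay, \emph{Affine Yangians and deformed double current algebras in type A}, Adv. Math. \textbf{211} (2007), 436--484.

\bibitem[GJU24]{GJU24} N. Guay, P. Jankovic, M. Ueda, \emph{Affine super Yangians and deformed double current superalgebras}, arXiv:2404.07328.

\bibitem[GRW19]{GRW19} N. Guay, V. Regelskis, C. Wendlandt, \emph{Vertex representations for Yangians of Kac-Moody algebras}, J. \'Ec. polytech. Math. \textbf{6} (2019), 665--706.

\bibitem[Her09]{Her09} D. Hernandez, \emph{Quantum toroidal algebras and their representations}, Selecta Math. \textbf{14} (2009), 701--725.

\bibitem[HJ12]{HJ12} D. Hernandez, M. Jimbo, \emph{Asymptotic representations and Drinfeld rational fractions}, Compos. Math. \textbf{148} (2012), 1593--1623.

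\bibitem[KN18]{KN18} R. Kodera, H. Nakajima, \emph{Quantized Coulomb branches of Jordan quiver gauge theories and cyclotomic rational Cherednik algebras}, Proc. Sympos. Pure Math. \textbf{98} (2018), 49--78.

\bibitem[Lu21]{Lu21} K. Lu, \emph{Schur-Weyl duality for quantum toroidal superalgebras}, arXiv:2109.09005.

\bibitem[Lus89]{Lus89} G. Lusztig, \emph{Affine Hecke algebras and their graded version}, J. Amer. Math. Soc. \textbf{2} (1989), 599--635.

\bibitem[Lus99]{Lus99} G. Lusztig, \emph{Subregular nilpotent elements and bases in K-theory}, Canad. J. Math. \textbf{51} (1999), 1194--1225.

\bibitem[Mac03]{Mac03} I. G. Macdonald, \emph{Affine Hecke algebras and orthogonal polynomials}, Cambridge Univ. Press, 2003.

\bibitem[Man14]{Man14} M. Mansuy, \emph{Quantum extremal loop weight modules and monomial crystals}, Pacific J. Math. \textbf{267} (2014), 185--241.

\bibitem[MRY90]{MRY90} R. Moody, S. Eswara Rao, T. Yokonuma, \emph{Toroidal Lie algebras and vertex representations}, Geom. Dedicata \textbf{35} (1990), 283--307.

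\bibitem[Nak99]{Nak99} H. Nakajima, \emph{Lectures on Hilbert schemes of points on surfaces}, Amer. Math. Soc., 1999.

\bibitem[Nak01]{Nak01} H. Nakajima, \emph{Quiver varieties and finite dimensional representations of quantum affine algebras}, J. Amer. Math. Soc. \textbf{14} (2001), 145--238.

\bibitem[Var00]{Var00} M. Varagnolo, \emph{Quiver varieties and Yangians}, Lett. Math. Phys. \textbf{53} (2000), 273--283.

\bibitem[VV96]{VV96} M. Varagnolo, E. Vasserot, \emph{Schur duality in the toroidal setting}, Comm. Math. Phys. \textbf{182} (1996), 469--483.

\bibitem[VV98]{VV98} M. Varagnolo, E. Vasserot, \emph{Double-loop algebras and the Fock space}, Invent. Math. \textbf{133} (1998), 133--159.

\bibitem[VV04]{VV04} M. Varagnolo, E. Vasserot, \emph{From double affine Hecke algebras to quantized affine Schur algebras}, Int. Math. Res. Not. (2004), no. 26, 1299--1333.

\end{thebibliography}

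\end{document}
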